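\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}

\begin{document}

\title[Relative hyperbolicity of free-by-free groups is undecidable]{Relative hyperbolicity of free extensions of free groups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a free-by-free group is hyperbolic, and that none decides whether it is relatively hyperbolic. This holds for a fiber $\F$ of fixed rank, even when the given automorphisms are known to be a basis of a free subgroup of $\Out(\F)$. If the rank of the fiber is allowed to vary, it holds for two automorphisms. In particular, hyperbolicity cannot be recognized among residually finite groups given by aspherical presentations together with a solution to the word problem. The same construction shows that it is undecidable whether a finitely generated subgroup of $\Out(\F)$, or of $\mathrm{GL}_d(\Z)$, is free.
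\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a free group of finite rank $n\geq3$. The preimage in $\Aut(\F)$ of a subgroup $Q<\Out(\F)$ is an extension
\[1\to\F\to E_Q\to Q\to1.\]
A list $\phi_1,\dots,\phi_k\in\Aut(\F)$ determines the free-by-free group
\[E(\phi_1,\dots,\phi_k)=\langle\,\F,t_1,\dots,t_k\mid t_ixt_i^{-1}=\phi_i(x),\ x\in\F\,\rangle=\F\rtimes F_k.\]
This is $E_Q$ when the outer classes of the $\phi_i$ are a free basis of $Q$. We call a group \emph{relatively hyperbolic} if it is hyperbolic relative to a finite, possibly empty, collection of proper subgroups. We call $Q$ \emph{purely atoroidal} if no nontrivial element of $Q$ fixes a nontrivial conjugacy class.

Ghosh and G\"ultepe \cite{GG} ask for necessary and sufficient conditions on $Q$ that make $E_Q$ relatively hyperbolic, and for a way to check such conditions. They obtain a criterion in terms of laminations and invariant subgroup systems, for groups generated by sufficiently high powers and for cusp-preserving peripheral structures. For $k=1$ the answer is complete, and it can be checked by an algorithm. We study the corresponding questions for arbitrary $k$.

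\begin{question}
Is there an algorithm that decides whether $E(\phi_1,\dots,\phi_k)$ is hyperbolic, or relatively hyperbolic?
\end{question}

\begin{question}
Is there an algorithm that decides whether $\phi_1,\dots,\phi_k$ generate a free subgroup of $\Out(\F)$?
\end{question}

Both answers are negative, because the geometry of the extension can record the outcome of an arbitrary computation.

\begin{theorem}\label{main}
For every Turing machine $\mathcal T$ there are a free group $\F$ of finite rank and an algorithm that converts each input $w$ of $\mathcal T$ into a finite list $\phi_1,\dots,\phi_k\in\Aut(\F)$ with the following properties. Let $Q_w<\Out(\F)$ be the subgroup generated by the list, and let $E_w=E(\phi_1,\dots,\phi_k)$.
\begin{enumerate}
\item If $\mathcal T$ accepts $w$, then the list is a free basis of $Q_w$ and $E_w$ is hyperbolic.
\item If $\mathcal T$ runs forever on $w$, then the list is a free basis of $Q_w$ and $E_w$ is not relatively hyperbolic.
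\item If $\mathcal T$ rejects $w$, then $Q_w$ is not free and $E_w$ contains $\F\times\Z$.
\end{enumerate}
In every case $Q_w$ is purely atoroidal.
\end{theorem}

\begin{corollary}\label{cor}
None of the following problems can be solved by an algorithm.
\begin{enumerate}
\item For a suitable fixed $n$: given a basis of a free, purely atoroidal subgroup $Q<\Out(F_n)$, decide whether $E_Q$ is hyperbolic. The same holds for relative hyperbolicity.
\item For any fixed, sufficiently large $n$: given a basis of a free subgroup $Q<\Out(F_n)$, decide whether $E_Q$ is hyperbolic. The same holds for deciding whether $Q$ is purely atoroidal.
\item Given $n$ and $\phi,\psi\in\Aut(F_n)$, decide whether $E(\phi,\psi)$ is hyperbolic. The same holds for relative hyperbolicity.
\item For suitable fixed $n$ and $d$: given finitely many elements of $\Out(F_n)$, or of $\mathrm{GL}_d(\Z)$, decide whether they generate a free group. The same holds for deciding whether they are a free basis.
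\end{enumerate}
\end{corollary}

So a necessary and sufficient condition of the kind sought in \cite{GG} cannot in general be checked from the automorphisms. Free-by-free groups are residually finite, their standard presentations are aspherical, and their word problem is uniformly solvable. Hence hyperbolicity is not recursive modulo the word problem, in the terminology of \cite{GMW}.

\subsection{From Turing machines to free subgroups}
The link between machines and automorphisms is a class of negatively curved $2$-complexes made of right-angled $24$-gons with colored sides. We call them \emph{colored complexes} (Definition \ref{def:col}).

\begin{theorem}\label{thm:machine}
For every Turing machine $\mathcal T$ there are a compact connected colored complex $Y$ and an algorithm that converts each input $w$ into a finite connected graph $S_w$ immersed in $Y^{(1)}$. The induced homomorphism $\theta_w\colon\pi_1S_w\to\pi_1Y$ has the following properties.
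\begin{enumerate}
\item If $\mathcal T$ accepts $w$, then $\theta_w$ is a quasi-isometric embedding.
\item If $\mathcal T$ runs forever on $w$, then $\theta_w$ is injective but is not a quasi-isometric embedding.
\item If $\mathcal T$ rejects $w$, then the image of $\theta_w$ has nonzero second rational homology.
\end{enumerate}
\end{theorem}

We enlarge $S_w$ by attaching a polygon whenever more than half of its boundary is present. This process carries out the computation. Until a rejecting state appears, each new polygon has a free edge, so the fundamental group does not change.

\subsection{From free subgroups to (relative) hyperbolicity}
The second ingredient turns distortion in $\pi_1Y$ into the failure of relative hyperbolicity.

\begin{theorem}\label{thm:transfer}
Let $Y$ be a compact connected colored complex. There are a finite index subgroup $\Gamma<\pi_1Y$, a free group $\F$ of finite rank and a homomorphism $\rho\colon\Gamma\to\Aut(\F)$ such that $\rho(g)$ fixes no nontrivial conjugacy class when $g\neq1$, and such that the following are equivalent for every homomorphism $\theta\colon F_k\to\Gamma$.
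\begin{enumerate}
\item $\theta$ is a quasi-isometric embedding.
\item $\F\rtimes_{\rho\theta}F_k$ is hyperbolic.
\item $\F\rtimes_{\rho\theta}F_k$ is relatively hyperbolic.
\end{enumerate}
\end{theorem}

Since $\rho$ must respect the relations of $\Gamma$, we cannot obtain flaring by passing to high powers. Instead we use graphs that are unions of $24$ spanning trees, one for each color. Crossing a side of a polygon collapses one tree and expands it in a different way. Adjacent colors move opposite ends of the edges, so these operations commute around each vertex.

\subsection{History and motivation}
A free-by-cyclic group is hyperbolic exactly when its monodromy has no periodic conjugacy class \cite{BF,Br}. Hyperbolicity is semidecidable \cite{Pa}, so it is decidable for these groups. Such a group is relatively hyperbolic exactly when its monodromy grows exponentially \cite{Gh,DL,Ha}, and this can be read from a relative train track map \cite{BH}. For larger $Q$, hyperbolic extensions were constructed by Bestvina--Feighn--Handel \cite{BFH}, following Mosher \cite{Mo}, and later by Dowdall--Taylor \cite{DT} and Uyanik \cite{Uy}. Relatively hyperbolic ones were constructed in \cite{GG}.

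The Adian--Rabin theorem shows that hyperbolicity of a general presentation is undecidable, but its proof uses groups with unsolvable word problem. Miller \cite{Mi} found free-by-free groups with unsolvable conjugacy and isomorphism problems. His groups visibly contain $\Z^2$. The closest predecessor of Theorem \ref{thm:machine} is the theorem of Bridson--Wise \cite{BW} that quasiconvexity of finitely generated subgroups of a hyperbolic group is undecidable. It relies on the Rips construction \cite{Ri}, whose kernel is not free. For matrices, freeness of \emph{semigroups} was shown to be undecidable in \cite{KBS}; see \cite{DR} for recent work on a related decision problem for matrix groups.

Several of our tools are borrowed. Encoding relations by long words without repeated corners follows Rips \cite{Ri} and Wise \cite{Wi}. Attaching missing shells is standard in small cancellation theory \cite{MW}. The use of separability to map a finite cover into a quotient of Bourdon's building \cite{Bo} follows Haglund \cite{Hag}. Lemma \ref{lem:match} is a switching argument in the manner of Erd\H os--Sachs \cite{ES}, and Lemma \ref{lem:obstruct} adapts the proof of exponential divergence in \cite{Si}.

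We do not know whether the problems remain undecidable when both $n$ and $k$ are fixed. Our results make no claim about groups generated by sufficiently high powers.

\subsection{Plan of the paper}
Section \ref{sec:prelim} collects the tools we use. In Section \ref{sec:flare} we construct a flaring bundle of graphs. Theorem \ref{thm:transfer} is proved in Section \ref{sec:transfer}. In Section \ref{sec:machine} we prove Theorem \ref{thm:machine}, and then Theorem \ref{main} and Corollary \ref{cor}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Flaring and the combination theorem}
We write $|\cdot|$ for word length in a free group and $\|\cdot\|$ for cyclically reduced length.

\begin{theorem}[Bestvina--Feighn]\label{thm:BF}
Let $F_k$ act on $\F$ by automorphisms. Suppose there is $m\geq1$ such that
\[\max\{\|q^{-1}\alpha\|,\|q'^{-1}\alpha\|\}\geq3\|\alpha\|\]
for every conjugacy class $\alpha$ of $\F$ and all $q,q'\in F_k$ with $|q|=|q'|=m$ and $|q^{-1}q'|=2m$. Then $\F\rtimes F_k$ is hyperbolic.
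\end{theorem}

This is the combination theorem of \cite{BF}, in the form used in \cite[Section 5]{BFH}. To see that hallways flare, let $g\in\F$ be represented by the middle segment of a thin hallway of length $2m$. The end segments represent $q^{-1}(g)$ and $q'^{-1}(g)$ up to factors of bounded length. After appending at most one letter, $g$ is cyclically reduced. So one end has length at least $3|g|-O(1)$.

We also use the following consequence \cite{BF,KM}: an amalgam of two hyperbolic groups is hyperbolic if the edge group is quasiconvex in both and malnormal in one.

\subsection{Relative hyperbolicity}\label{sec:rh}
Let $E$ be a torsion-free relatively hyperbolic group with a finite generating set. The \emph{relative Cayley graph} is obtained by adding all peripheral elements as generators. An element is \emph{loxodromic} if the relative length of its powers grows linearly. We use three facts.
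\begin{itemize}
\item[(RH1)] There is $\nu$ such that, in any geodesic triangle of the relative Cayley graph, each vertex of a side is within \emph{word} distance $\nu$ of a vertex of another side \cite[Theorem 3.26]{Os}.
\item[(RH2)] If $P$ is peripheral and $g\notin P$, then $P\cap gPg^{-1}$ is trivial \cite[Proposition 2.36]{Os}.
\item[(RH3)] A nontrivial subgroup without loxodromic elements is conjugate into a peripheral subgroup \cite{Tu,Os}.
\end{itemize}

\subsection{Colored complexes and tight maps}
Throughout, $p=24$, and the elements of $\Z/p$ are called \emph{colors}. Two colors are \emph{close} if their difference is $0$ or $\pm1$, and \emph{distant} otherwise. At most one color is close to both members of a distant pair.

\begin{definition}\label{def:col}
A \emph{colored complex} is a locally finite $2$-complex with the following structure. Each vertex has a type in $\Z/p$. Each edge has a color $s$ and is directed from a vertex of type $s$ to a vertex of type $s+1$. Each $2$-cell is attached along a directed cycle of length $p$. No two $2$-cells share a \emph{corner}, that is, a pair of consecutive edges.
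\end{definition}

Vertex links are simple bipartite graphs. So if each $2$-cell is a regular right-angled hyperbolic polygon, a colored complex $Y$ is locally CAT$(-1)$ \cite[II.5]{BrH}. In particular $Y$ is aspherical, and two closed geodesics with different images are not freely homotopic. If $Y$ is compact, then $\pi_1Y$ is torsion-free and hyperbolic.

Joining the center of each polygon to the midpoints of its sides gives a nonpositively curved square complex. By Agol \cite{Ag} and Haglund--Wise \cite{HW}, if $Y$ is compact then \emph{$\pi_1Y$ is linear over $\Z$ and its quasiconvex subgroups are separable}.

\begin{definition}
A color-preserving combinatorial map $Z\to Y$ of connected colored complexes is \emph{tight} if it is an immersion on $1$-skeleta and satisfies the following condition. If a path of $13$ edges in $Z$ maps to a subpath of the boundary of a $2$-cell $P$, then it is a subpath of the boundary of a $2$-cell over $P$.
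\end{definition}

\begin{lemma}\label{lem:tight}
A tight map $Z\to Y$ is injective on fundamental groups. If $Z$ and $Y$ are compact, then $\pi_1Z\to\pi_1Y$ is a quasi-isometric embedding.
\end{lemma}

\begin{proof}
Let $\gamma$ be the image in $\widetilde Y$ of a geodesic of $\widetilde Z^{(1)}$. It is immersed, and by tightness it does not contain $13$ consecutive edges of a $2$-cell. Let $\gamma'$ be a geodesic of $\widetilde Y^{(1)}$ with the same endpoints, and let $D$ be a reduced disc diagram between them.

Pieces are single edges. By \cite[Theorem 9.4]{MW}, $D$ is a single cell, or a ladder, or has at least three spurs or shells with at most three interior edges. Such a shell has at least $21$ consecutive edges on $\partial D$. So, like a spur, it contains an endpoint of $\gamma$ in the interior of its outer path. Hence $D$ is a single cell or a ladder running from one endpoint to the other.

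Each $2$-cell of $D$ has at most two interior edges and at most $12$ edges on $\gamma$, so it has at least $10$ edges on $\gamma'$. Therefore $|\gamma|\leq2|\gamma'|$, and both claims follow.
\end{proof}

\subsection{Queue machines}\label{sec:queue}
A \emph{queue machine} consists of a finite alphabet $A$, a set of \emph{rejecting} letters, and a partial map $\delta\colon A\times A\to A\times\{0,1\}$ that is undefined when its first argument is rejecting. An input is a word $x_1\cdots x_m$ with $m\geq2$ and no rejecting letter. Put $r_m=1$. For $j\geq m$, if $\delta(x_j,x_{r_j})=(x,\epsilon)$, then \emph{step $j$} sets
\[x_{j+1}=x,\qquad r_{j+1}=r_j+\epsilon.\]
If $\delta(x_j,x_{r_j})$ is undefined, the run stops. It rejects if $x_j$ is rejecting and accepts otherwise. Note that $r_j<j$.

\begin{lemma}\label{lem:queue}
Every Turing machine is simulated, with the same outcome and a computable translation of inputs, by a queue machine whose runs on translated inputs satisfy
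\begin{equation}\label{eq:Q}
r_i=r_j\ \text{ and }\ i\neq j\quad\Longrightarrow\quad x_i\neq x_j.
\end{equation}
\end{lemma}

\begin{proof}
A Turing machine is simulated by a clockwise machine \cite{NW}. Such a machine has a finite control and a circular tape. In each move it removes the front symbol of the tape and appends one or two symbols at the back.

Take as letters the triples (symbol, control state, flag), with flag $0$ or $1$. The tape is the sequence of symbols of $x_{r_j},\dots,x_j$, and the current state is that of $x_j$. A move that appends one symbol is a single step with flag $0$ and $\epsilon=1$. A move that appends two symbols takes two steps. The first keeps the old state and has flag $1$ and $\epsilon=0$. The second writes the new state and has flag $0$ and $\epsilon=1$. At most two indices $j$ have the same $r_j$, and their flags differ.
\end{proof}

\section{Flaring in a bundle of graphs}\label{sec:flare}

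\subsection{The base}\label{sec:base}
Given nonempty finite sets $L_s$, $s\in\Z/p$, define a colored complex $B$ as follows. Its $2$-cells, called \emph{chambers}, are the tuples $c\in\prod_sL_s$. The edge of color $s$ of $c$ is the tuple obtained by deleting the coordinate $c_s$. The vertex of type $s$ of $c$ is obtained by deleting $c_{s-1}$ and $c_s$. Every vertex link is a complete bipartite graph.

A \emph{gallery} in the universal cover $\widetilde B$ is a sequence of chambers in which consecutive ones are distinct and share an edge. The passage from $C_{i-1}$ to $C_i$ is \emph{crossing $i$}, and its color $s_i$ is the color of the shared edge. Galleries define a metric on the set of chambers. This metric is hyperbolic, since $\pi_1B$ acts properly and cocompactly. In a geodesic gallery,
\begin{equation}\label{eq:red}
\text{between two crossings of the same color $s$ there is a crossing of a color distant from $s$.}
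\end{equation}
Indeed, the links are complete bipartite, so consecutive crossings of colors $s$ and $s\pm1$ can be interchanged. If \eqref{eq:red} failed, we could make two crossings of color $s$ consecutive and then shorten the gallery.

\subsection{The fibers}
For a color $t$, a parity $\epsilon\in\{0,1\}$ and a chamber $c$ of $B$, put
\[\iota(t,\epsilon,c)=\big(t,\ \epsilon,\ (c_s:\ s\equiv\epsilon\bmod2,\ s\text{ distant from }t)\big).\]
Let $I$ be the set of all these triples. Choose a large prime $N$ and distinct elements $\beta_\iota\in\Z/N$ for $\iota\in I$. For each color $t$, let $\mathcal E_t$ be a copy of $\Z/N$. For $\iota=\iota(t,\epsilon,c)$, let $P_\iota$ be the set of orbits of the involution $e\mapsto\beta_\iota-e$ of $\mathcal E_t$. It has $(N+1)/2$ elements. Take two sets $V_0,V_1$ of that size and bijections $\pi_\iota\colon P_\iota\to V_\epsilon$, to be specified in Lemma \ref{lem:sep}.

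The graph $X_c$ has vertex set $V_0\sqcup V_1$ and edge set $\bigsqcup_t\mathcal E_t$. An edge $e\in\mathcal E_t$ has \emph{color} $t$ and has two \emph{ends}, $(e,0)$ and $(e,1)$. The end $h=(e,\epsilon)$ is attached at the vertex
\[h_c=\pi_\iota(\text{orbit of }e)\in V_\epsilon,\qquad \iota=\iota(t,\epsilon,c).\]

Let $T_t\subset X_c$ be the subgraph formed by the edges of color $t$. It contains all $N+1$ vertices and has $N$ edges. It is connected, because the product of two distinct involutions $e\mapsto\beta-e$ is a nontrivial translation of $\Z/N$. (This is the classical perfect one-factorization of a complete graph.) So \emph{$T_t$ is a spanning tree, and it depends only on the coordinates of $c$ distant from $t$}.

\begin{lemma}\label{lem:match}
Given $\Delta,r,l$, there is $n_0$ with the following property. Let $\mathcal G$ be a finite graph with degrees at most $\Delta$. For $1\leq i\leq r$, let $U_i,U_i'$ be disjoint sets of vertices with $|U_i|=|U'_i|\geq n_0$. Then we can add to $\mathcal G$ a perfect matching between $U_i$ and $U_i'$ for every $i$, so that no added edge lies on a cycle of length at most $l$.
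\end{lemma}

\begin{proof}
Degrees remain at most $\Delta+r$, so balls of radius $l$ have at most $b=b(\Delta,r,l)$ vertices. Let $n_0>4b$. Take partial matchings with the required property and with as many edges as possible.

Suppose $u\in U_i$ and $v\in U_i'$ are not covered by the $i$th matching. Let $\Omega$ be the union of the balls of radius $l$ about $u$ and $v$. Every uncovered vertex of $U'_i$ lies in $\Omega$, since otherwise we could join it to $u$. So the $i$th matching has more than $2b$ edges, and one of them, $u'v'$ with $u'\in U_i$, is disjoint from $\Omega$.

Replace $u'v'$ by $uv'$ and $u'v$. A cycle of length at most $l$ through a new edge would contain a path in the old graph, avoiding $u'v'$, that joins either $\{u,v\}$ to $\{u',v'\}$, or $u'$ to $v'$. The first case contradicts the choice of $u'v'$. In the second, the old edge $u'v'$ lay on a short cycle. So the enlarged system still has the required property, which contradicts maximality.
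\end{proof}

\begin{lemma}[Separation of ends]\label{lem:sep}
For large $N$ the bijections $\pi_\iota$ can be chosen as follows. Let $c\neq c'$ differ only in the coordinate $s$. Let $h=(e,\epsilon)$, where $\epsilon\equiv s\bmod2$ and the color of $e$ is distant from $s$. Let $h'\neq h$ be an end of an edge $e'$ whose color is not $s$. Then
\[d_{T_s}(h_c,h'_c)+d_{T_s}(h_{c'},h'_{c'})\geq6.\]
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the graph whose vertex set is the disjoint union of the sets $\mathcal E_t$, $P_\iota$, $V_0$ and $V_1$, and in which each element of $\mathcal E_t$ is joined to its orbits. Its degrees are bounded independently of $N$. By Lemma \ref{lem:match} we can choose the $\pi_\iota$ so that, after they are added as matchings, no matching edge lies on a cycle of length at most $28$.

The path from $h_c$ to $h'_c$ in $T_s$ gives a walk from $e$ to $e'$ in the enlarged graph, of length $4+4d_{T_s}(h_c,h_c')$. The chamber $c'$ gives a second such walk. If the inequality fails, the two form a closed walk of length at most $28$.

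Let $t$ be the color of $e$, and put $\iota=\iota(t,\epsilon,c)$ and $\iota'=\iota(t,\epsilon,c')$. Then $\iota\neq\iota'$. Suppose that $h'=(e',\epsilon)$ with $e'\in\mathcal E_t$. Then $e'\neq e$, and $e+e'$ equals at most one of $\beta_\iota,\beta_{\iota'}$. By symmetry we may assume in this case that $e+e'\neq\beta_\iota$.

Consider the matching edge at the orbit of $e$ in $P_\iota$. The first walk uses it at the start and, by our assumption, not at the end. The middle parts of both walks use only matchings of color $s$. The two ends of the second walk do not use the matching $\pi_\iota$. So the closed walk traverses this edge exactly once, and the edge lies on a cycle of length at most $28$. This is a contradiction.
\end{proof}

\subsection{The monodromy}
Suppose that chambers $c,c'$ share a vertex. They then agree outside two consecutive coordinates, an even one $s$ and an odd one $s'$. The trees $T_s$ and $T_{s'}$ are the same in $X_c$ and $X_{c'}$. Orient all edges from $V_0$ to $V_1$. Define $f_{cc'}\colon X_c\to X_{c'}$ to be the identity on vertices, and put
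\[f_{cc'}(e)=[(e,0)_c,(e,0)_{c'}]_{T_s}\cdot e\cdot[(e,1)_{c'},(e,1)_c]_{T_{s'}},\]
where the brackets denote reduced paths in the indicated tree.

This map fixes $T_s$ and $T_{s'}$. Hence $f_{c'c''}f_{cc'}$ is homotopic to $f_{cc''}$ relative to the vertices whenever the three chambers contain the same vertex. If $c$ and $c'$ share an edge of color $s$, then only ends of the same parity as $s$ move, and they slide along $T_s$. So $f_{cc'}$ does not depend on which endpoint of that edge is used.

Fix a base vertex $*\in V_0$. For each cell of $B$, we have identified the groups $\pi_1(X_c,*)$ over all chambers $c$ containing that cell, compatibly with passing to faces. These identifications form a local system of groups on $B$. Choose a chamber $C^*$ of $\widetilde B$ lying over $c^*$, and put $\F=\pi_1(X_{c^*},*)$. The local system is trivial on $\widetilde B$. Thus every chamber $C$ of $\widetilde B$ determines a graph $X_C$ marked by $\F$, and there is a monodromy
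\[\rho\colon\pi_1B\to\Aut(\F).\]

Fix a nontrivial conjugacy class $\alpha$ of $\F$. Let $\ell_t(C)$ be the number of edges of color $t$ in the circuit that represents $\alpha$ in $X_C$, and put $\ell(C)=\sum_t\ell_t(C)$. For $g\in\pi_1B$, the number $\ell(gC^*)$ is comparable to $\|\rho(g)^{-1}\alpha\|$, with constants independent of $g$ and $\alpha$. Since $T_t$ is a tree with $N$ edges,
\begin{equation}\label{eq:tree}
\ell(C)\leq(N+1)\sum_{t'\neq t}\ell_{t'}(C)\qquad\text{for every color }t.
\end{equation}

\begin{lemma}\label{lem:convex}
Let $C\neq C'$ share an edge of color $s$. Then $\ell_t(C)=\ell_t(C')$ for all $t\neq s$, and
\begin{equation}\label{eq:convex}
\ell_s(C)+\ell_s(C')\geq3\,\ell_t(C)\qquad\text{for all $t$ distant from $s$}.
\end{equation}
In particular, $\ell(C')\leq(N+1)\ell(C)$.
\end{lemma}

\begin{proof}
Collapsing $T_s$ turns $X_C$ and $X_{C'}$ into the same marked rose. So the two circuits cross the same cyclically reduced sequence of edges outside $T_s$. Between two consecutive such edges there is a \emph{gap}, bounded by distinct ends $h$ and $h'$. In each graph the gap is filled by the reduced path of $T_s$ between these ends.

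Each occurrence of an edge of color $t$ has one end of the same parity as $s$, and this end bounds a gap. A gap is bounded by at most two such ends. By Lemma \ref{lem:sep}, a gap bounded by at least one of them contributes at least $6$ to $\ell_s(C)+\ell_s(C')$. This proves \eqref{eq:convex}. The last claim follows from \eqref{eq:tree}.
\end{proof}

\subsection{Conjugacy flaring}
Fix a geodesic gallery. For crossing $i$, put $a_i^-=\ell_{s_i}(C_{i-1})$ and $a_i=\ell_{s_i}(C_i)$. The crossing \emph{rises} if $a_i\geq a_i^-$. In that case \eqref{eq:convex} gives
\begin{equation}\label{eq:rise}
\ell_t(C_i)\leq a_i\qquad\text{for all $t$ distant from $s_i$}.
\end{equation}

\begin{lemma}\label{lem:rise}
Suppose that $i<j$, that crossing $i$ rises, and that $s_i$ and $s_j$ are distant.
\begin{enumerate}
\item If no crossing between $i$ and $j$ has color $s_i$ or $s_j$, then $a_j\geq2a_i\geq2a_j^-$.
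\item Crossing $j$ rises.
\item All crossings after $j$ rise, with at most one exception.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $a_j^-=\ell_{s_j}(C_i)\leq a_i$ by \eqref{eq:rise}. Also $a_j+a_j^-\geq3\ell_{s_i}(C_j)=3a_i$ by \eqref{eq:convex}. The claim follows.

We prove (2) by induction on $j-i$. By (1), we may assume that some crossing $k$ between $i$ and $j$ has color $s_i$ or $s_j$. If $s_k=s_i$, then \eqref{eq:red} gives $l$ between $i$ and $k$ with $s_l$ distant from $s_i$, and $l,k,j$ rise in turn. If $s_k=s_j$, then \eqref{eq:red} gives $l$ between $k$ and $j$ with $s_l$ distant from $s_j$, and $k,l,j$ rise in turn.

For (3), there is at most one color $t_0$ close to both $s_i$ and $s_j$. Later crossings of any other color rise by (2). Between two later crossings of color $t_0$ there is a crossing of a color distant from $t_0$. That crossing rises, and hence so does the second crossing of color $t_0$.
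\end{proof}

\begin{lemma}\label{lem:grow}
If three consecutive crossings rise, then one of them multiplies $\ell$ by at least $1+\eta$, where $\eta=1/(2p(N+1))$.
\end{lemma}

\begin{proof}
By \eqref{eq:red}, either two consecutive crossings among the three have distant colors, or the colors are $s,s+1,s+2$ or $s,s-1,s-2$. In either case there are crossings $i<j$ with distant colors and a color $t_0$ such that every crossing between them has color $t_0$, and every $t\neq t_0$ is distant from $s_i$ or from $s_j$. Lemma \ref{lem:rise}(1) applies to $i$ and $j$.

Let $t\neq t_0$. If $t$ is distant from $s_j$, then $\ell_t(C_{j-1})=\ell_t(C_j)\leq a_j$. Otherwise $\ell_t(C_{j-1})=\ell_t(C_i)\leq a_i\leq a_j$. By \eqref{eq:tree}, $\ell(C_{j-1})\leq p(N+1)a_j$. Finally,
\[\ell(C_j)-\ell(C_{j-1})=a_j-a_j^-\geq a_j/2.\qedhere\]
\end{proof}

\begin{proposition}[Flaring]\label{prop:flare}
There are $\kappa>0$ and $\lambda>1$, independent of $\alpha$, with the following property. If $C$ lies on a geodesic gallery from $C'$ to $C''$, and $m=\min\{d(C,C'),d(C,C'')\}$, then
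\[\max\{\ell(C'),\ell(C'')\}\geq\kappa\lambda^m\ell(C).\]
\end{proposition}

\begin{proof}
Each crossing changes $\ell$ by a factor of at most $N+1$, so we may assume $m>p$. Among the $p+1$ crossings that follow $C$, two have the same color. By \eqref{eq:red} there are $i<j<k$ among them with $s_j$ distant from $s_i=s_k$.

Suppose that $j$ rises. By Lemma \ref{lem:rise}(3), all crossings after $k$ rise, with at most one exception. Group them into consecutive triples and apply Lemma \ref{lem:grow}. This gives $\ell(C'')\geq\kappa\lambda^m\ell(C)$ with $\lambda=(1+\eta)^{1/3}$.

If $j$ does not rise, then it rises in the reversed gallery. The same argument, applied to $j$ and $i$, gives the bound for $\ell(C')$.
\end{proof}

\section{From quasi-isometric embeddings to relative hyperbolicity, and back}\label{sec:transfer}

\subsection{Mapping a finite cover to the base}

\begin{proposition}\label{prop:cover}
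Every compact connected colored complex $Y$ has a finite cover that admits a tight map to a complex $B$ as in Section \ref{sec:base}.
\end{proposition}

\begin{proof}
For a colored complex $Z$, let $W_s(Z)$ be the subgraph formed by the edges of color $s$ and the vertices of types $s$ and $s+1$. We may assume that $Y$ has edges of all colors: otherwise $Y$ is a graph, and we attach a $2$-cell at one vertex and restrict the resulting map.

Call the components of $W_s(\widetilde Y)$ \emph{walls}, and the components of its complement \emph{regions}. Two edges of color $s$ at a vertex make an angle of at least $\pi$. So walls are convex trees in the CAT$(-1)$ metric.

The frontier of a small regular neighborhood of a wall $T$ is a graph. Its vertices are the edges of colors $s\pm1$ that meet $T$, and its edges are the $2$-cells that have a side in $T$. Since no corner is repeated, the natural map from this graph to $T$ is an immersion. It therefore embeds each component. Since $\widetilde Y$ is simply connected, the graph dual to the frontier components of all walls is a tree. So a region $U$ contains at most one frontier component of $T$. This has three consequences.
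\begin{itemize}
\item[(a)] Distinct edges of colors $s\pm1$ that meet $T$ at the same vertex have their interiors in distinct regions.
\item[(b)] Let $e_1e_2e_3$ be a directed path with colors $s-1,s,s+1$. If the interiors of $e_1$ and $e_3$ lie in the same region, then the path lies on a $2$-cell.
\item[(c)] The closure of $U$ is convex. Indeed, a geodesic that leaves it through a wall $T$ must return through the convex subtree $\overline U\cap T$.
\end{itemize}

By (c), the stabilizer of a region is quasiconvex, and hence separable. Up to $\pi_1Y$, there are finitely many pairs of distinct regions $U,U'$ whose closures meet a common closed edge of color $s$ or a common vertex. If $U'=gU$, choose a normal subgroup $\Gamma$ of finite index with $g\notin\Gamma\,\mathrm{Stab}(U)$. Intersect these subgroups over all such pairs and all $s$. In the corresponding cover $Y'$, the two regions of each pair have distinct images.

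Let $L_s$ be the set of components of $Y'\setminus W_s(Y')$. Send each cell of $Y'$ to the tuple of components that contain its interior. The coordinates that are undefined are exactly those deleted in Section \ref{sec:base}. So we obtain a combinatorial map $Y'\to B$. By (a) and the choice of $Y'$, it is an immersion on $1$-skeleta.

Suppose that a directed path $e_1e_2e_3$, with $e_2$ of color $s$, maps into the boundary of a chamber. Then $e_1$ and $e_3$ have the same $s$th coordinate. By (b) and the choice of $Y'$, the path lies on a $2$-cell of $Y'$. For a longer path, the $2$-cells given by consecutive triples share a corner, so they coincide. This $2$-cell maps to the given chamber, again because a corner determines a $2$-cell. Thus the map is tight.
\end{proof}

\subsection{An obstruction to relative hyperbolicity}

\begin{lemma}\label{lem:obstruct}
Suppose that $E=\F\rtimes F_k$ is relatively hyperbolic and that $x\in\F$ is loxodromic. Then there is $K$ such that
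\[|q|\leq K\log_2|q^{-1}xq|+K\qquad\text{for all }q\in F_k,\]
where $|q^{-1}xq|$ is the word length in $\F$.
\end{lemma}

\begin{proof}
Generate $E$ by bases of $\F$ and $F_k$. Consider a path of length $L\geq1$ in the Cayley graph, and a relative geodesic with the same endpoints. By (RH1) and repeated bisection of the path, each vertex of the relative geodesic is within word distance $\nu\lceil\log_2L\rceil$ of the path.

Let $u=|q|\geq2$. Choose $J=O(u)$ so that $x^J$ has relative length at least $4u$. On a relative geodesic from $1$ to $x^J$, choose a vertex $v$ at relative distance at least $2u$ from both ends. Apply the first paragraph to the path that spells $x^J$ in $\F$. It shows that the image of $v$ in $F_k$ has length $O(\log u)$.

Now apply it to the path that spells $q\cdot(q^{-1}xq)^J\cdot q^{-1}$, with the middle part written in $\F$. This path has length at most $2u+J|q^{-1}xq|$. Its first and last parts are at distance at least $u$ from $v$. Its middle part projects to $q$, so it is at distance at least $u-O(\log u)$ from $v$. Hence $u\leq\nu\log_2|q^{-1}xq|+O(\log u)$, which proves the lemma.
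\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Take $Y'\to B$ from Proposition \ref{prop:cover}, and put $\Gamma=\pi_1Y'$. By Lemma \ref{lem:tight}, $\Gamma\to\pi_1B$ is an injective quasi-isometric embedding. Let $\rho$ be the restriction of the monodromy of Section \ref{sec:flare}.

Assume (1). Let $q,q'\in F_k$ satisfy $|q|=|q'|=m$ and $|q^{-1}q'|=2m$. By the Morse lemma there is $K$, depending only on $\theta$, such that a geodesic gallery from $\theta(q)C^*$ to $\theta(q')C^*$ contains a chamber within distance $K$ of $C^*$ and at distance at least $m/K-K$ from both ends. Proposition \ref{prop:flare} gives
\[\max\{\|\rho\theta(q)^{-1}\alpha\|,\|\rho\theta(q')^{-1}\alpha\|\}\geq\kappa'\lambda^{m/K}\|\alpha\|,\]
with $\kappa'>0$ independent of $m$, $q$, $q'$ and $\alpha$. For large $m$, Theorem \ref{thm:BF} gives (2).

Every $g\neq1$ in $\Gamma$ generates a quasi-isometrically embedded copy of $\Z$. The same estimate therefore shows that $\rho(g)$ fixes no nontrivial conjugacy class.

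Clearly (2) implies (3). Assume (3). By (RH2), the normal subgroup $\F$ is not contained in a proper peripheral subgroup. By (RH3), it contains a loxodromic element $x$. Since $\Gamma$ is finitely generated, $\log_2|\rho(g)^{-1}(x)|\leq K'|g|_\Gamma+K'$ for some $K'$ and all $g\in\Gamma$. Lemma \ref{lem:obstruct} now bounds $|q|$ by a linear function of $|\theta(q)|_\Gamma$. This is (1).
\end{proof}

\section{From Turing machines to free-by-free groups}\label{sec:machine}

Fix a queue machine that simulates $\mathcal T$ as in Lemma \ref{lem:queue}.

\subsection{The graph of a run}
We use directed graphs whose vertices carry letters of $A$ and whose arcs have one of five \emph{kinds}: loop, $\mathsf n$, $\bar{\mathsf n}$, $\mathsf r$, $\bar{\mathsf r}$. Every vertex has exactly one arc of the first kind. Each arc of kind $\mathsf n$ or $\mathsf r$ comes with a reverse arc of kind $\bar{\mathsf n}$ or $\bar{\mathsf r}$. We will not mention the loops and reverse arcs when describing a graph.

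The graph $D_A$ has vertex set $A$, with one $\mathsf n$-arc and one $\mathsf r$-arc for each ordered pair of letters, equal or not. Every graph of the above type maps canonically to $D_A$.

Let $x_1,x_2,\dots$ be the finite or infinite run on the translation $x_1\cdots x_m$ of $w$. The graph $D_w$ has a vertex $j$ with letter $x_j$ for each term of the run. It has arcs $j\xrightarrow{\mathsf n}j+1$, and arcs $j\xrightarrow{\mathsf r}r_j$ for $j\geq m$. By \eqref{eq:Q}, the map $D_w\to D_A$ is injective on the arcs leaving any vertex and on the arcs entering any vertex. Let $D_{w,j}$ be the subgraph spanned by $1,\dots,j$.

A \emph{rule} is a triple of letters $\tau=(x,y,z)$ for which $\delta(x,y)=(x',\epsilon)$ is defined. Its \emph{model} $D_\tau$ has vertices $a,b,c,d$ with letters $x,y,z,x'$, and arcs
\[a\xrightarrow{\mathsf r}b,\qquad b\xrightarrow{\mathsf n}c,\qquad a\xrightarrow{\mathsf n}d,\qquad d\xrightarrow{\mathsf r}b^*.\]
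Here $b^*=b$ if $\epsilon=0$, and $b^*=c$ if $\epsilon=1$. Step $j$ of the run has the rule $\tau=(x_j,x_{r_j},x_{r_j+1})$. It determines a map
\[D_\tau\to D_{w,j+1},\qquad(a,b,c,d)\mapsto(j,\,r_j,\,r_j+1,\,j+1).\]
The five arcs at $d$ map bijectively onto the arcs of $D_{w,j+1}$ that are not in $D_{w,j}$. The other arcs map into $D_{w,j}$.

\subsection{The complex $Y$}
For each rule $\tau$ consider five walks in $D_\tau$, of which the first two coincide:
\[\text{(i) }a\,d\,a,\qquad\text{(ii) }a\,d\,a,\qquad\text{(iii) }b^*d\,a,\qquad\text{(iv) }a\,d\,b^*,\qquad\text{(v) }a\,d\,d\,a.\]
Extend each to a closed walk of length $24$ as follows. Using arcs between $a,b,c$, complete it to a closed walk at $a$ of length at most $4$. Then follow the loop at $a$ at most three times, and fill the remaining length with copies of $a\,b\,c\,b\,a$. In the resulting cyclic walk,
\begin{equation}\label{eq:context}
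\text{every subwalk of length $13$ contains }a\to b\to c.
\end{equation}
Index the arcs of this walk by $\Z/p$ in each of the $p$ cyclic ways. This gives $5p$ \emph{patterns} $\omega=(\omega_s)_{s\in\Z/p}$ for each rule. For each rejecting letter, add $p$ further patterns, each of which follows the loop at that letter $p$ times.

Choose a prime $M$ larger than the number of patterns, and assign distinct nonzero elements $\kappa_\omega\in\Z/M$ to the patterns.

The \emph{blow-up} $D^\sharp$ of a directed graph $D$ has a vertex $(v,s)$ of type $s$ for each vertex $v$ and each color $s$. For each arc $\sigma\colon v\to v'$, each color $s$ and each \emph{index} $\mu\in\Z/M$, it has an edge $(\sigma,s,\mu)$ from $(v,s)$ to $(v',s+1)$. A pattern $\omega$ and an element $\mu\in\Z/M$ determine a directed cycle $P(\omega,\mu)$, whose edge of color $s$ is
\[(\omega_s,s,\mu)\ \text{ for $s$ even},\qquad(\omega_s,s,\mu+\kappa_\omega)\ \text{ for $s$ odd}.\]
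We keep all these cycles except those with $\omega$ of type (ii) and $\mu=0$.

Let $Y$ be obtained from $D_A^\sharp$ by attaching a $2$-cell along the image of each kept cycle. A corner consists of one even and one odd edge. The difference of their indices determines $\kappa_\omega$, hence $\omega$, and then either index determines $\mu$. So no corner is repeated, and $Y$ is a compact connected colored complex.

\subsection{The complex of a run}
Let $Z_w$ be obtained from $D_w^\sharp$ as follows. For each step of the run, with rule $\tau$, attach $2$-cells along the images of the kept cycles of $D_\tau^\sharp$. If the run rejects, attach also the $pM$ cells of the rejecting letter over the last vertex. Put $S_w=D_{w,m}^\sharp$. This finite connected graph is computable from $w$.

The natural map $Z_w\to Y$ is an immersion on $1$-skeleta. Two $2$-cells of $Z_w$ with a common corner lie over the same cell of $Y$, so they have the same boundary by uniqueness of path lifting. The boundary of a cell attached at step $j$ determines $j$, since $j+1$ is the largest vertex of $D_w$ that it visits. So the two cells are equal, and $Z_w$ is a colored complex.

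\begin{lemma}\label{lem:Ztight}
The map $Z_w\to Y$ is tight.
\end{lemma}

\begin{proof}
Let $\gamma$ be a directed path of $13$ edges in $Z_w$ that maps into the boundary of a $2$-cell $P$ of $Y$. If $P$ belongs to a rejecting letter, then $\gamma$ lies over the last vertex of a rejecting run, where we attached a lift of $P$.

Otherwise $P$ belongs to a rule $\tau=(x,y,z)$. By \eqref{eq:context}, two consecutive edges of $\gamma$ lie over arcs
\[j\xrightarrow{\mathsf r}r_j\xrightarrow{\mathsf n}r_j+1\]
with letters $x,y,z$. Thus $j\geq m$ and $\delta(x_j,x_{r_j})$ is defined. So step $j$ takes place, and its rule is $\tau$. At that step we attached a lift of $P$ containing these two edges. By uniqueness of path lifting, it contains $\gamma$.
\end{proof}

\begin{lemma}\label{lem:collapse}
The map $\pi_1S_w\to\pi_1Z_w$ is onto. It is an isomorphism unless the run rejects.
\end{lemma}

\begin{proof}
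The cells of a rejecting letter are attached without adding edges. So it suffices to show that the vertices, edges and $2$-cells contributed by step $j$ can be added by elementary expansions. We name the vertices of $D_w$ involved by their names in the model.

Fix a color $s$. At the new vertex $(d,s)$ there are $M$ incoming edges over $a\to d$ and $M$ outgoing edges over $d\to a$. Each cell of type (i) or (ii) through $(d,s)$ contains one edge from each of these two sets, and its other edges are old. So the two patterns define two perfect matchings between the sets. They are translations by distinct elements of $\Z/M$. Since $M$ is prime, their union is a single cycle through all $2M$ edges. One cell of type (ii) was omitted, which leaves a path. Add $(d,s)$ together with the first edge of this path. Then add the cells in order along the path, each with the next edge as a free edge.

Do this for every $s$. Each edge over $b^*\to d$, over $d\to b^*$, or over the loop at $d$ lies in exactly one cell of this step, of type (iii), (iv) or (v) respectively. All other edges of that cell are now present. Add these remaining edges together with their cells.
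\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:machine}]
By Lemmas \ref{lem:tight}, \ref{lem:Ztight} and \ref{lem:collapse}, $\pi_1Z_w$ embeds in $\pi_1Y$ as the image of $\theta_w$. Moreover, $\theta_w$ is injective unless the run rejects.

If the run accepts, then $Z_w$ is compact. So $\theta_w$ is a quasi-isometric embedding by Lemma \ref{lem:tight}.

Suppose that the run is infinite. Let $\gamma_j$ be the cycle of length $p$ over the loop at $j$ in which every edge has index $0$. Since each $\kappa_\omega$ is nonzero, no corner of $\gamma_j$ belongs to a $2$-cell. So $\gamma_j$ is a closed geodesic of $Z_w$. The $\gamma_j$ are disjoint, so they represent infinitely many conjugacy classes of the free group $\pi_1S_w\cong\pi_1Z_w$. Their cyclically reduced lengths are therefore unbounded. Their images in $\pi_1Y$ have bounded translation length. Hence $\theta_w$ is not a quasi-isometric embedding.

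Suppose that the run rejects. The subcomplex of $Z_w$ over the last vertex is connected and has $p$ vertices, $pM$ edges and $pM$ cells of dimension two. Its Euler characteristic is $p>1$, so it carries a nonzero $2$-cycle. Since $Z_w$ is two-dimensional and aspherical, $H_2(\pi_1Z_w;\mathbb Q)\neq0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Take $Y$ from Theorem \ref{thm:machine}, and take $\Gamma$, $\F$ and $\rho$ from Theorem \ref{thm:transfer}. These are finite data that depend only on $\mathcal T$. Fix once and for all a path from each vertex of $Y$ to the base point.

Given $w$, compute a free basis $q_1,\dots,q_k$ of the finite index subgroup $F_k=\theta_w^{-1}(\Gamma)$ of $\pi_1S_w$, and return $\phi_i=\rho\theta_w(q_i)$. Then $E_w=\F\rtimes_{\rho\theta_w}F_k$. By Theorem \ref{thm:transfer}, $\Gamma$ embeds in $\Out(\F)$ as a purely atoroidal subgroup. So $Q_w\cong\theta_w(F_k)$ is purely atoroidal.

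Being a quasi-isometric embedding is unaffected by passing to finite index subgroups. Hence (1) and (2) follow from Theorems \ref{thm:machine} and \ref{thm:transfer}. In case (3), $\theta_w(F_k)$ has nonzero second rational homology, by transfer. So $Q_w$ is not free, and some nontrivial element of $F_k$ acts trivially on $\F$. This element and $\F$ generate $\F\times\Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\mathcal T_1$ be a machine that never rejects and has an undecidable halting set. Let $\mathcal T_2$ be a machine whose sets of accepted and rejected inputs are recursively inseparable.

Part (1) is Theorem \ref{main} for $\mathcal T_1$. For $\Out(F_n)$, part (4) is Theorem \ref{main} for $\mathcal T_2$. For matrices, apply Theorem \ref{thm:machine} to $\mathcal T_2$ and compose $\theta_w$ with a fixed embedding of $\pi_1Y$ in $\mathrm{GL}_d(\Z)$.

For the other two parts we make two observations. First, $k\geq2$, so we can effectively realize $F_k$ as a subgroup of index $k-1$ in $F_2$. Second, if $E_w$ is hyperbolic, then $F_k$ is quasiconvex and malnormal in $E_w$. It is quasiconvex because it is a retract. If it were not malnormal, then projecting to $F_k$ would show that a nontrivial element of $\F$ commutes with a nontrivial element of $F_k$. This would give a subgroup $\Z^2$.

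For (2), use $\mathcal T_2$ and fix any $r\geq3$. By \cite[Theorem 5.2]{BFH} there is a hyperbolic group $F_r\rtimes F_2$ in which $F_2$ embeds in $\Out(F_r)$. Let $F_k$ act on $\F*F_r$ by its two actions on the factors. It embeds in $\Out(\F*F_r)$, and the extension is
\[E_w*_{F_k}(F_r\rtimes F_k).\]
If $w$ is accepted, this amalgam is hyperbolic, so $F_k$ is purely atoroidal. If $w$ is rejected, a nontrivial element of $F_k$ fixes $\F$ pointwise, so neither property holds. An algorithm for either problem would separate the accepted inputs from the rejected ones.

For (3), use $\mathcal T_1$ and put $E^+=E_w*_{F_k}F_2$. By Bass--Serre theory, the kernel of the retraction $E^+\to F_2$ is a free product of $k-1$ conjugates of $\F$. Hence $E^+=E(\phi,\psi)$ for two computable automorphisms of this free group. If $\mathcal T_1$ halts on $w$, then $E^+$ is hyperbolic by the second observation.

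Suppose that $\mathcal T_1$ does not halt on $w$ and that $E^+$ is relatively hyperbolic. If $\F$ contains a loxodromic element, apply Lemma \ref{lem:obstruct} to $E^+$ and to the elements $q\in F_k$. As in the proof of Theorem \ref{thm:transfer}, it follows that $\theta_w$ is a quasi-isometric embedding, which is false. So by (RH3), $\F$ lies in a conjugate $P$ of a peripheral subgroup. By (RH2), $P$ contains $E_w$, which normalizes $\F$. It then contains $F_2$, which commensurates $F_k$. Thus $P=E^+$, a contradiction.
\end{proof}

\begin{thebibliography}{GMW}
\footnotesize

\bibitem[Ag]{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem[BF]{BF} M. Bestvina and M. Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992); addendum and correction, 43 (1996).

\bibitem[BFH]{BFH} M. Bestvina, M. Feighn and M. Handel, \emph{Laminations, trees, and irreducible automorphisms of free groups}, Geom. Funct. Anal. 7 (1997).

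\bibitem[BH]{BH} M. Bestvina and M. Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. 135 (1992).

\bibitem[Bo]{Bo} M. Bourdon, \emph{Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow}, Geom. Funct. Anal. 7 (1997).

\bibitem[BrH]{BrH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BW]{BW} M. Bridson and D. Wise, \emph{Malnormality is undecidable in hyperbolic groups}, Israel J. Math. 124 (2001).

\bibitem[Br]{Br} P. Brinkmann, \emph{Hyperbolic automorphisms of free groups}, Geom. Funct. Anal. 10 (2000).

\bibitem[DL]{DL} F. Dahmani and R. Li, \emph{Relative hyperbolicity for automorphisms of free products and free groups}, J. Topol. Anal. 14 (2022).

\bibitem[DR]{DR} R. Dong and E. Rauzy, \emph{Torsion-freeness problem for matrix groups}, arXiv:2609.15378.

\bibitem[DT]{DT} S. Dowdall and S. Taylor, \emph{Hyperbolic extensions of free groups}, Geom. Topol. 22 (2018).

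\bibitem[ES]{ES} P. Erd\H os and H. Sachs, \emph{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg 12 (1963).

\bibitem[Gh]{Gh} P. Ghosh, \emph{Relative hyperbolicity of free-by-cyclic extensions}, Compos. Math. 159 (2023).

\bibitem[GG]{GG} P. Ghosh and F. G\"ultepe, \emph{Relative hyperbolicity of free extensions of free groups}, arXiv preprint, 2023.

\bibitem[GMW]{GMW} D. Groves, J. Manning and H. Wilton, \emph{Recognizing geometric $3$-manifold groups using the word problem}, arXiv preprint, 2012.

\bibitem[Ha]{Ha} M. Hagen, \emph{A remark on thickness of free-by-cyclic groups}, Illinois J. Math. 63 (2019).

\bibitem[Hag]{Hag} F. Haglund, \emph{Commensurability and separability of quasiconvex subgroups}, Algebr. Geom. Topol. 6 (2006).

\bibitem[HW]{HW} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

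\bibitem[KM]{KM} O. Kharlampovich and A. Myasnikov, \emph{Hyperbolic groups and free constructions}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem[KBS]{KBS} D. Klarner, J.-C. Birget and W. Satterfield, \emph{On the undecidability of the freeness of integer matrix semigroups}, Internat. J. Algebra Comput. 1 (1991).

\bibitem[MW]{MW} J. McCammond and D. Wise, \emph{Fans and ladders in small cancellation theory}, Proc. London Math. Soc. 84 (2002).

\bibitem[Mi]{Mi} C. F. Miller III, \emph{On group-theoretic decision problems and their classification}, Ann. of Math. Studies 68, 1971.

\bibitem[Mo]{Mo} L. Mosher, \emph{A hyperbolic-by-hyperbolic hyperbolic group}, Proc. Amer. Math. Soc. 125 (1997).

\bibitem[NW]{NW} T. Neary and D. Woods, \emph{P-completeness of cellular automaton Rule 110}, ICALP 2006, Lecture Notes in Comput. Sci. 4051.

\bibitem[Os]{Os} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).

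\bibitem[Pa]{Pa} P. Papasoglu, \emph{An algorithm detecting hyperbolic groups}, in Geometric and computational perspectives on infinite groups, Amer. Math. Soc., 1996.

\bibitem[Ri]{Ri} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).

\bibitem[Si]{Si} A. Sisto, \emph{On metric relative hyperbolicity}, arXiv preprint, 2012.

\bibitem[Tu]{Tu} P. Tukia, \emph{Convergence groups and Gromov's metric hyperbolic spaces}, New Zealand J. Math. 23 (1994).

\bibitem[Uy]{Uy} C. Uyanik, \emph{Hyperbolic extensions of free groups from atoroidal ping-pong}, Algebr. Geom. Topol. 19 (2019).

\bibitem[Wi]{Wi} D. Wise, \emph{Incoherent negatively curved groups}, Proc. Amer. Math. Soc. 126 (1998).

\end{thebibliography}

\end{document}
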